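\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\proof}{{\bf Proof: }}
\newcommand{\remark}{{\bf Remark: }}
\newcommand{\example}{{\bf Example: }}
\newcommand{\examples}{{\bf Examples: }}
\newcommand{\questions}{{\bf Questions: }}
\newcommand{\hb}{\hspace*{\fill}$\Box$}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\End}{{\rm End}}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\Br}{{\rm Br}}
\newcommand{\SI}{{\rm SI}}
\newcommand{\codim}{{\rm codim}\,}
\newcommand{\udim}{\underline{\dim}\,}
\newcommand{\sst}{{\rm sst}}
\newcommand{\st}{{\rm st}}
\newcommand{\Gm}{{\bf G}_m}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\parindent0pt
\parskip1ex

\title{\bf Families of quiver representations and\\ Schofield's partial tilting conjecture}
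\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The moduli spaces constructed by A. King (\cite{Ki}) turn the representations of a quiver $Q$ into objects of algebraic geometry. A fine moduli space $M$ carries a universal representation, consisting of vector bundles $U_i$ for the vertices of $Q$ and maps between them for the arrows. A conjecture of A. Schofield from the 1990s (see \cite{Hi}, \cite{BBFPR}) predicts that $U=\bigoplus_iU_i$ is a partial tilting bundle, that is,
$$H^p(M,U_i^\vee\otimes U_j)=0\quad\mbox{for all $p>0$ and all vertices $i,j$.}$$
It is usually formulated for quivers without oriented cycles and the canonical stability.

In this paper we prove the conjecture, for every quiver, for every stability and in every characteristic. It follows that all fine quiver moduli spaces are infinitesimally rigid.

The vanishing was proved by K. Altmann and L. Hille for thin dimension vectors and the canonical stability (\cite{AH}), and by A. Craw for quiver flag varieties (\cite{Cr}). The strongest result known to us is due to P. Belmans, A.-M. Brecan, H. Franzen, G. Petrella and M. Reineke (\cite{BBFPR}). They derive vanishing and rigidity in characteristic zero from Teleman's quantization theorem, provided the dimension vector $d$ is {\it strongly amply stable}. This means that $\langle e,d-e\rangle\leq-2$ for every destabilizing dimension vector $e$. Under the same hypothesis, the derived category of $Q$ is embedded into that of $M$ in \cite{BBFR}. The hypothesis forces the unstable locus to have codimension at least two, and it is more restrictive than this condition.

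Our starting point is the idea of M. Reineke in \cite{Re1}: one multiplies whole families of representations by forming all their extensions, and the codimension of a product is controlled by the generic homomorphisms between the factors. The unstable locus is a union of such products, with factors admitting no generic homomorphisms. The codimension of each of these products turns out to be exactly the bound needed in Teleman's weight argument. So only the products of codimension one can cause trouble.

Along these divisors the weight estimate really fails. We deal with them by inverting their equation and shifting the stability by a large multiple of its weight. This leaves the semistable locus unchanged, but it changes the products describing the unstable locus in such a way that the estimate applies again.

For quivers without oriented cycles, the divisors can even be removed by passing to a quiver with fewer vertices. This determines the endomorphism algebra of $U$, which is always hereditary. It also decides a conjecture of M. Reineke and S. Schr\"oer on Brauer groups (\cite{RS}) for these quivers: we prove it for generic stabilities, and show that it can fail for special ones. Schofield also asked for a completion of $U$ to a tilting bundle; this further problem is not solved here.

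The sections are arranged in the following way.

In section 2, we recall the product of families and its codimension formula (Lemma \ref{codim}), and we use it to stratify the unstable locus (Lemma \ref{strata}).

Section 3 contains the weight argument (Proposition \ref{compare}) and the shift of the stability (Lemma \ref{shift}). They combine to a vanishing theorem on the semistable locus (Theorem \ref{main}), which implies Schofield's conjecture and rigidity (Corollaries \ref{schofield}, \ref{rigid}).

In section 4, we remove the unstable divisors (Theorem \ref{reduce}), and we describe the summands of $U$ and the vector fields on $M$ (Corollary \ref{endo}).

Section 5 gives the application to Brauer groups (Theorem \ref{brauer}).

\section{Products of families and the unstable locus}

Let $k$ be an algebraically closed field of arbitrary characteristic, and let $Q$ be a finite quiver with set of vertices $I$. Oriented cycles are allowed in this section and the next. For $d,e\in{\bf Z}I$, we put
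$$\langle d,e\rangle=\sum_{i\in I}d_ie_i-\sum_{\alpha:i\to j}d_ie_j,\qquad |d|=\sum_{i\in I}d_i.$$
We fix a dimension vector $d$. After deleting vertices, we can assume that $d$ is sincere, that is, all $d_i$ are positive. Put $V_i=k^{d_i}$. The group $G=G_d=\prod_i{\rm GL}(V_i)$ acts on the space of representations
$$R=R_d=\bigoplus_{\alpha:i\to j}\Hom_k(V_i,V_j).$$

\begin{definition}[\cite{Re1}] A family is an irreducible, closed, $G_e$-stable subvariety of some $R_e$. The product ${\cal A}*{\cal B}$ of two families consists of the representations having a subrepresentation in ${\cal B}$ with quotient in ${\cal A}$. For $0\leq e\leq d$, we write
$${\cal E}_e=R_{d-e}*R_e\subset R.$$
\end{definition}

Given $e$, decompose $V_i=k^{e_i}\oplus k^{d_i-e_i}$. Let $P_e\subset G$ be the stabilizer of the first summands, and let $Z_e\subset R$ be the subspace of representations
$$X=\left[\begin{array}{cc}X'&\zeta\\0&X''\end{array}\right],$$
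with its projection $p:Z_e\to R_e\times R_{d-e}$. The smooth irreducible variety $Y_e=G\times^{P_e}Z_e$ consists of the pairs $(X,X')$ of a representation and a subrepresentation of dimension vector $e$. The projection $m:Y_e\to R$ is proper with image ${\cal E}_e$, so ${\cal E}_e$ is again a family.

The next lemma is a case of (\cite{Re1}, Theorem 2.7), and goes back to \cite{Sc2}. We include the proof, since we allow cycles and positive characteristic.

\begin{lemma}\label{codim} We have $\codim{\cal E}_e\geq-\langle e,d-e\rangle$. Equality holds if $\Hom(X',X'')=0$ for some $X'\in R_e$ and $X''\in R_{d-e}$.
\end{lemma}

\proof We have
$$\dim Y_e=\sum_ie_i(d_i-e_i)+\dim R-\sum_{\alpha:i\to j}e_i(d_j-e_j)=\dim R+\langle e,d-e\rangle,$$
which gives the inequality. The kernel of the differential of $m$ at $(X,X')$ consists of the first order deformations of $X'$ as a subrepresentation of $X$. It is therefore $\Hom(X',X/X')$. Under the additional assumption, $m$ is unramified at $(X'\oplus X'',X')$, hence generically finite onto its image. \hb

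Let $\lambda_e:\Gm\to G$ be the one-parameter subgroup acting by $t$ on the summands $k^{e_i}$ and trivially on the summands $k^{d_i-e_i}$. Groups act on functions by $(gh)(X)=h(g^{-1}X)$. The following facts are read off from the block form.
\begin{itemize}
\item[(W1)] The weights of $\lambda_e$ on $k[Z_e]$ are $\leq0$, and the part of weight $0$ is $k[R_e\times R_{d-e}]$.
\item[(W2)] The weights of $\lambda_e$ on the coordinate ring of the unipotent radical of $P_e$ are $\leq0$, and $\lambda_e$ is central in the Levi subgroup $G_e\times G_{d-e}$.
\item[(W3)] The only weight of $\lambda_e$ on $R/Z_e$ is $-1$, and its weights on $\Hom_k(V_i,V_j)$ are $\leq1$.
\end{itemize}

For a linear form $\sigma(e)=\sum_i\sigma_ie_i$ on ${\bf Z}I$, let $k_\sigma$ be the one-dimensional $G$-module with character $\prod_i\det(g_i)^{\sigma_i}$. The weight of $\lambda_e$ on it is $\sigma(e)$. A semi-invariant of weight $\sigma$ is a function spanning a copy of $k_\sigma$. We abbreviate $\sigma(\udim X)$ to $\sigma(X)$.

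\begin{lemma}\label{semi} Let $h\in k[R]$ be a non-zero semi-invariant of weight $\chi$. Then $\chi(d)=0$. If $h(X)\neq0$, then $\chi(X')\leq0$ for all subrepresentations $X'\subset X$. If $\chi(e)=0$, then $h|_{Z_e}$ is the pull-back of a function on $R_e\times R_{d-e}$.
\end{lemma}

\proof The scalars act trivially on $R$, so $\chi(d)=0$. The function $h|_{Z_e}$ has weight $\chi(e)$ for $\lambda_e$, and it is non-zero if $h(X)\neq0$ for some $X\in{\cal E}_e$. Now apply (W1). \hb

A stability is a linear form $\theta$ with $\theta(d)=0$. A representation $X\in R$ is semistable if $\theta(X')\leq0$ for all subrepresentations $X'$. It is stable if the inequality is strict for $0\neq X'\neq X$, and unstable if it is not semistable. We obtain open subsets $R^\st\subset R^\sst\subset R$, and {\it we always assume $R^\sst\neq\emptyset$}. By \cite{Ki}, $X$ is semistable if and only if some polynomial semi-invariant of weight $n\theta$, with $n>0$, does not vanish at $X$.

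Put $\mu(e)=\theta(e)/|e|$. An unstable $X$ has a unique non-zero subrepresentation $X^+$ for which the pair $(\mu(X^+),\dim X^+)$ is lexicographically maximal. This is the first step of the Harder-Narasimhan filtration (see \cite{Re2}). It is characterized by two properties: its non-zero subrepresentations have slope $\leq\mu(X^+)$, and the non-zero subrepresentations of $X/X^+$ have slope $<\mu(X^+)$. In particular,
$$\Hom(X^+,X/X^+)=0.$$

\begin{definition} Let $S_e$ be the set of unstable $X\in R$ with $\udim X^+=e$. Let $\Sigma$ be the set of all $e$ such that $S_e\neq\emptyset$, and put $c_e=-\langle e,d-e\rangle$.
\end{definition}

Enumerate $\Sigma=\{e^1,\ldots,e^s\}$ so that the pairs $(\mu(e^t),|e^t|)$ decrease weakly in the lexicographic order. Put
$$W_t=R\setminus(S_{e^1}\cup\ldots\cup S_{e^t}),$$
so that $W_0=R$ and $W_s=R^\sst$.

\begin{lemma}\label{strata} Let $e=e^t\in\Sigma$.
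\begin{enumerate}
\item The family ${\cal E}_e$ consists of unstable representations, and $\codim{\cal E}_e=c_e\geq1$.
\item The set $W_t$ is open in $R$, and $S_e={\cal E}_e\cap W_{t-1}$.
\item There is an open subset $B_e\subset R_e\times R_{d-e}$ such that $m$ induces an isomorphism $G\times^{P_e}p^{-1}(B_e)\simeq S_e$. In particular, $S_e$ is smooth. The restriction of its normal bundle to $p^{-1}(B_e)$ is a $P_e$-equivariant quotient, of rank $c_e$, of the trivial bundle with fibre $R/Z_e$.
\end{enumerate}
\end{lemma}

\proof Since $\theta(e)>0$, all points of ${\cal E}_e$ are unstable. Lemma \ref{codim} applies to $X^+$ and $X/X^+$ for any $X\in S_e$, and gives $\codim{\cal E}_e=c_e$. This number is positive because $R^\sst\neq\emptyset$.

Let $(X,X')\in Y_e$. Either $X'=X^+$, or $(\mu(X^+),\dim X^+)$ is strictly larger than $(\mu(e),|e|)$, in which case $X\notin W_{t-1}$. Hence $R\setminus W_t$ is the union of the closed sets ${\cal E}_{e^1},\ldots,{\cal E}_{e^t}$, and the second part follows.

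We also see that $m^{-1}(W_{t-1})$ consists of the pairs $(X,X^+)$ with $X\in S_e$. On this open set, $m$ is injective, and it is unramified since $\Hom(X^+,X/X^+)=0$. Being proper over $W_{t-1}$, it is a closed immersion into $W_{t-1}$. By the characterization of $X^+$, the condition $X'=X^+$ depends only on $X'$ and $X/X'$. So the open subset $Z_e\cap W_{t-1}$ of $Z_e$ has the form $p^{-1}(B_e)$ with $B_e$ open. Finally, the tangent space of $S_e$ at a point of $p^{-1}(B_e)$ contains $Z_e$. \hb

\section{The vanishing theorem}

For a $G$-module $V$ and a $G$-stable open subset $W\subset R$, we denote by $H^p_G(W,V)$ the equivariant cohomology of the bundle $V\otimes{\cal O}_W$, that is, its cohomology on the stack $[W/G]$. For a semi-invariant $h\in k[R]$, we put $R_h=\{X\in R\,:\,h(X)\neq0\}$.

The proof of the following proposition is the local cohomology argument of C. Teleman (\cite{Te}, see also \cite{HL}). We run it on the open set $R_h$, and with the one-parameter subgroups $\lambda_e$ in place of the optimal destabilizing ones.

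\begin{proposition}\label{compare} Let $h\in k[R]$ be a non-zero semi-invariant of weight $\chi$, and let $V$ be a finite dimensional $G$-module. Suppose that, for every $e\in\Sigma$ such that $S_e$ meets $R_h$,
\begin{enumerate}
\item $\chi(e)=0$,
\item all weights of $\lambda_e$ on $V$ are smaller than $c_e$.
\end{enumerate}
Then the restriction $H^p_G(R_h,V)\to H^p_G(R_h\cap R^\sst,V)$ is bijective for all $p$.
\end{proposition}

\proof We remove the strata one at a time. Fix $e=e^t$ such that $S=S_e\cap R_h$ is non-empty. It is a smooth closed subvariety of codimension $c=c_e$ in $W=W_{t-1}\cap R_h$. We have to show that the equivariant cohomology of $V\otimes{\cal O}_W$ with supports in $S$ vanishes.

Let ${\cal J}$ be the ideal sheaf of $S$ and ${\cal N}$ its normal bundle. The only non-zero local cohomology sheaf of ${\cal O}_W$ along $S$ is the one in degree $c$. It is the increasing union of the sheaves ${\cal E}xt^c({\cal O}_W/{\cal J}^n,{\cal O}_W)$, with successive quotients $\det{\cal N}\otimes({\rm Sym}^n{\cal N}^\vee)^\vee$. Thus it suffices to prove $H^*_G(S,{\cal F})=0$ for the bundles
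$${\cal F}=V\otimes\det{\cal N}\otimes({\rm Sym}^n{\cal N}^\vee)^\vee,\qquad n\geq0.$$

By Lemma \ref{strata}, the first assumption and Lemma \ref{semi}, we have $S\simeq G\times^{P_e}p^{-1}(B)$ for an open subset $B\subset B_e$. Hence
$$H^*_G(S,{\cal F})=H^*_{P_e}(p^{-1}(B),{\cal F}).$$
The zero section of $p^{-1}(B)\to B$ is fixed by $\lambda_e$. At its points, $\lambda_e$ acts on the fibre of ${\cal N}$ with the single weight $-1$, by Lemma \ref{strata} and (W3). By the second assumption, all weights on the fibres of ${\cal F}$ at these points are negative.

Let $B'\subset B$ be affine and open. The sections of ${\cal F}$ over $p^{-1}(B')$ form a finitely generated graded module over the coordinate ring of $p^{-1}(B')$, whose weights are $\leq0$ by (W1). By the graded Nakayama lemma, this module is generated by elements of negative weight, so all its weights are negative. Computing with a \v{C}ech complex, we see that all weights of $\lambda_e$ on the $P_e$-modules $H=H^q(p^{-1}(B),{\cal F})$ are negative.

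Let $P^u$ be the unipotent radical of $P_e$. The group $H^r(P^u,H)$ is a subquotient of $k[P^u]^{\otimes r}\otimes H$, so its weights are negative by (W2). Since $\lambda_e$ is central in the Levi subgroup, the cohomology of the latter with coefficients in $H^r(P^u,H)$ is zero. The Hochschild-Serre spectral sequence gives $H^*(P_e,H)=0$, and therefore $H^*_{P_e}(p^{-1}(B),{\cal F})=0$. \hb

\begin{corollary}\label{extend} For $n\geq0$, every regular function on $R^\sst$ which is semi-invariant of weight $n\theta$ is a polynomial on $R$.
\end{corollary}

\proof Apply the proposition with $h=1$ and $V=k_{-n\theta}$. For $e\in\Sigma$, the weight of $\lambda_e$ on $V$ is $-n\theta(e)\leq0<c_e$. \hb

The first assumption of Proposition \ref{compare} need not hold for the given stability. The next lemma shows how to arrange it.

\begin{lemma}\label{shift} Let $f\in k[R]$ be a semi-invariant of weight $\chi$ without zeros on $R^\sst$. Choose a positive integer $t$ such that $t>\theta(e)$ for all $0\leq e\leq d$, and put $\tilde\theta=\theta+t\chi$.
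\begin{enumerate}
\item The stabilities $\theta$ and $\tilde\theta$ have the same semistable locus in $R$.
\item If $X\in R_f$, and $X'\subset X$ is a subrepresentation with $\tilde\theta(X')>0$, then $\chi(X')=0$.
\end{enumerate}
\end{lemma}

\proof We have $\tilde\theta(d)=0$ by Lemma \ref{semi}. If $X$ is $\theta$-semistable, then $f(X)\neq0$. So $\chi(X')\leq0$ for all $X'\subset X$, and $X$ is $\tilde\theta$-semistable.

Conversely, let $X$ be $\tilde\theta$-semistable. Choose a polynomial semi-invariant $h$ of weight $n\tilde\theta$, with $n>0$, such that $h(X)\neq0$. The function $h'=h/f^{nt}$ is regular on $R^\sst$ and has weight $n\theta$. It is a polynomial by Corollary \ref{extend}. From $h=h'f^{nt}$ we get $h'(X)\neq0$, so $X$ is $\theta$-semistable.

In the second part, $\chi(X')$ is an integer $\leq0$. If it were negative, we would have $\tilde\theta(X')\leq\theta(X')-t<0$. \hb

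\begin{definition} An unstable divisor is an irreducible component of $R\setminus R^\sst$ of codimension one in $R$. Let $R^\circ$ be the complement of all unstable divisors, and let $c$ be the codimension of $R^\circ\setminus R^\sst$ in $R^\circ$ (with $c=\infty$ if this set is empty).
\end{definition}

By Lemma \ref{strata}, the unstable divisors are the products ${\cal E}_e$ with $e\in\Sigma$ and $c_e=1$. By construction, we always have $c\geq2$.

\begin{theorem}\label{main} Let $V$ be a tensor product of fewer than $c$ modules of the form $\Hom_k(V_i,V_j)$. Then
$$H^0_G(R^\sst,V)=(k[R^\circ]\otimes V)^G\quad\mbox{and}\quad H^p_G(R^\sst,V)=0\mbox{ for }p>0.$$
In particular, this holds for $V=k$ and for $V=\Hom_k(V_i,V_j)$, with no condition on $Q$, $d$ or $\theta$.
\end{theorem}

\proof Let $f$ be an equation of the union of the unstable divisors, with $f=1$ if there are none. This union is $G$-stable and the units of $k[R]$ are constant, so $f$ is a semi-invariant of some weight $\chi$. We have $R^\circ=R_f$.

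Replace $\theta$ by the stability $\tilde\theta$ of Lemma \ref{shift}. This changes none of $R^\sst$, $R^\circ$ and $c$. From now on, $\Sigma$ and the $S_e$ refer to $\tilde\theta$.

Suppose that $S_e$ contains a point $X\in R^\circ$. Applying the second part of Lemma \ref{shift} to $X^+$, we get $\chi(e)=0$. Moreover, ${\cal E}_e\cap R^\circ$ is a non-empty open subset of the family ${\cal E}_e$, and it lies in $R^\circ\setminus R^\sst$. Thus Lemma \ref{strata} yields
$$c_e=\codim{\cal E}_e\geq c.$$
By (W3), all weights of $\lambda_e$ on $V$ are smaller than $c$. So Proposition \ref{compare} applies with $h=f$. Since $R^\circ$ is affine, we obtain
$$H^p_G(R^\sst,V)=H^p(G,k[R^\circ]\otimes V).$$
This proves the theorem in characteristic zero, because $G$ is reductive.

In general, we use good filtrations (see \cite{Ja}, II.4). The modules $V_i$, $V_i^*$, $k_\sigma$ and $k[R]$ have good filtrations (see \cite{Do} for $k[R]$). This property is preserved by tensor products, and it implies the vanishing of higher $G$-cohomology. Now $k[R^\circ]\otimes V$ is the increasing union of the modules
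$$f^{-n}k[R]\otimes V\simeq k_{-n\chi}\otimes k[R]\otimes V,$$
and cohomology commutes with such unions. \hb

We say that the moduli space is {\it fine} if $R^\sst=R^\st$ and the $d_i$ have greatest common divisor $1$. This holds, for example, if $\theta(e)\neq0$ for all $0<e<d$. In this case, $R^\st$ is a principal $G/\Gm$-bundle over the smooth moduli space $M$, which is projective if $Q$ has no oriented cycles. For any $\sigma$ with $\sigma(d)=-1$, the modules $V_i\otimes k_\sigma$ descend to the bundles $U_i$ of a universal representation (see \cite{Ki}).

\begin{corollary}\label{schofield} Let $M$ be any fine moduli space of quiver representations. Then $H^p(M,U_i^\vee\otimes U_j)=0$ for all $p>0$ and all $i,j\in I$. In particular, Schofield's partial tilting conjecture holds.
\end{corollary}

\proof The bundle $U_i^\vee\otimes U_j$ is the descent of $\Hom_k(V_i,V_j)$. The linearly reductive group of scalars acts trivially on this module and on $R$. Hence $H^p(M,U_i^\vee\otimes U_j)=H^p_G(R^\sst,\Hom_k(V_i,V_j))$, and Theorem \ref{main} applies. \hb

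\begin{corollary}\label{rigid} For every fine moduli space $M$, we have $H^p(M,T_M)=0$ for all $p>0$. In particular, $M$ is infinitesimally rigid.
\end{corollary}

\proof The tangent sequence of the principal bundle $R^\st\to M$ descends to an exact sequence
\begin{equation}\label{tangent}
0\to{\cal O}_M\to\bigoplus_{i\in I}U_i^\vee\otimes U_i\to\bigoplus_{\alpha:i\to j}U_i^\vee\otimes U_j\to T_M\to0.
\end{equation}
By Theorem \ref{main}, the first three terms have no higher cohomology. So the same is true for the last one. \hb

\examples
\begin{enumerate}
\item Let $Q$ have $n\geq2$ arrows from $1$ to $2$, and take $d=(1,1)$ and $\theta=(1,-1)$. Then $M={\bf P}^{n-1}$ and $c=n$. The $n$-th tensor power of $\Hom_k(V_2,V_1)$ descends to ${\cal O}(-n)$, which has higher cohomology. So the bound in Theorem \ref{main} is sharp.
\item Let $Q$ have an arrow $\alpha:1\to2$, an arrow $1\to3$ and two arrows $2\to3$. Take $d=(1,1,1)$ and $\theta=(2,-1,-1)$. Then $M={\bf P}^2$, and there is one unstable divisor, namely ${\cal E}_{(1,0,1)}=\{X_\alpha=0\}$. The invariant section $X_\alpha^{-1}$ of $\Hom_k(V_2,V_1)$ over $R^\sst$ does not extend to $R$. So $R^\circ$ cannot be replaced by $R$ in Theorem \ref{main}.
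\end{enumerate}

\section{Removing the unstable divisors}

From now on, $Q$ has no oriented cycles. In the last example, contracting $\alpha$ exhibits $M$ as a moduli space for the quiver with two vertices and three arrows, without unstable divisors. For thin dimension vectors, such contractions appear in \cite{AH}. In general, they will be replaced by the passage to a perpendicular category.

We need some results of H. Derksen and J. Weyman. Denote by $\SI(d)_\sigma$ the space of polynomial semi-invariants of weight $\sigma$ on $R_d$. Let $E$ be a representation of dimension vector $a$ with $\langle a,d\rangle=0$. For $X\in R_d$, let $c^E(X)$ be the determinant of the standard map
\begin{equation}\label{standard}
\bigoplus_{i\in I}\Hom_k(E_i,X_i)\to\bigoplus_{\alpha:i\to j}\Hom_k(E_i,X_j),
\end{equation}
whose kernel is $\Hom(E,X)$ and whose cokernel is $\Ext^1(E,X)$. It has weight $\langle a,-\rangle$ as a function of $X$, and weight $-\langle-,d\rangle$ as a function of $E$.
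\begin{itemize}
\item[(S1)] The functions $c^E$ span the ring of semi-invariants on $R_d$. If $E'\subset E$ satisfies $\langle\udim E',d\rangle=0$, then $c^E$ is a non-zero scalar multiple of $c^{E'}c^{E/E'}$ (\cite{DW1}).
\item[(S2)] The spaces $\SI(d)_{\langle a,-\rangle}$ and $\SI(a)_{-\langle-,d\rangle}$ have the same dimension, denoted by $a\circ d$ (\cite{DW1}).
\item[(S3)] If $a\circ d=1$, then $a\circ nd=1$ for all $n\geq1$ (the generalized Fulton conjecture, proved in \cite{DW2} by an argument of P. Belkale).
\end{itemize}
Since the coordinate rings have good filtrations, the numbers $a\circ d$ are determined by formal characters. In particular, they do not depend on the characteristic.

\begin{lemma}\label{exc} Every unstable divisor has an irreducible equation of the form $c^E$, where $\End(E)=k$ and $\Ext^1(E,E)=0$.
\end{lemma}

\proof Let $f$ be an irreducible equation of the divisor, and let $\chi$ be its weight. For $h\in\SI(d)_\chi$, the quotient $h/f$ is an invariant regular function on $R^\sst$. It is a polynomial by Corollary \ref{extend}, hence constant because $Q$ has no oriented cycles. So $\SI(d)_\chi=kf$. By (S1), we can assume $f=c^E$ for some $E$. Its dimension vector $a$ satisfies $\chi=\langle a,-\rangle$ and $a\circ d=1$.

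Since $c^E\neq0$, the representation $E$ is semistable for $-\langle-,d\rangle$. Suppose it is not stable. Then (S1) writes $f$ as a product of two semi-invariants $c^{E'}$ and $c^{E/E'}$ with $0\neq E'\neq E$. Their weights are non-zero, since the Euler form is non-degenerate and $d$ is sincere. This contradicts the irreducibility of $f$. So $E$ is stable, and $\End(E)=k$.

By (S2) and (S3), the moduli space of semistable representations of dimension vector $a$, which is ${\rm Proj}\bigoplus_n\SI(a)_{-n\langle-,d\rangle}$, is a point. Thus the open set of stable points of $R_a$ is the orbit of $E$, which implies $\Ext^1(E,E)=0$. \hb

For $E$ as in the lemma, let $E^\perp$ be the category of all $kQ$-modules $X$, of arbitrary dimension, such that $\Hom(E,X)=0=\Ext^1(E,X)$. We use the following facts from \cite{GL} and \cite{Sc1}. There is a ring epimorphism $kQ\to\Lambda$ identifying the category of $\Lambda$-modules with $E^\perp$. The algebra $\Lambda$ is Morita equivalent to the path algebra of a quiver without oriented cycles having $|I|-1$ vertices. The dimension vectors of $E$ and of the simple $\Lambda$-modules form a basis of ${\bf Z}I$.

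\begin{theorem}\label{reduce} Let $r$ be the number of unstable divisors. There exist a quiver $Q'$ without oriented cycles, whose set of vertices $I'$ has $|I|-r$ elements, a sincere dimension vector $d'$, a stability $\theta'$, and an isomorphism of stacks
$$[R^\circ/G]\simeq[R_{d'}/G_{d'}]$$
with the following properties.
\begin{enumerate}
\item It identifies the semistable loci and the stable loci. In particular, $(Q',d',\theta')$ has no unstable divisors.
\item Each tautological bundle $V_i$ becomes a direct sum of copies of the tautological bundles $V'_j$, and every $V'_j$ occurs for some $i$.
\item There is an embedding of ${\bf Z}I'$ onto a direct summand of ${\bf Z}I$ which maps ${\bf N}I'$ into ${\bf N}I$, maps $d'$ to $d$, and along which $\theta$ restricts to $\theta'$.
\end{enumerate}
\end{theorem}

\proof By induction on $r$, it suffices to remove one unstable divisor at the cost of one vertex. Let $f=c^E$ be its equation as in Lemma \ref{exc}, with weight $\chi=\langle\udim E,-\rangle$. Let $Q'$ be the quiver of $\Lambda$. Restriction of modules to $kQ$ gives an embedding ${\bf Z}I'\to{\bf Z}I$ onto a direct summand, which maps ${\bf N}I'$ into ${\bf N}I$. Its image contains $d$, because $R_f\neq\emptyset$. We define $d'$ and $\theta'$ by the third property.

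Let $C$ be a commutative $k$-algebra and $X\in R(C)$. The map (\ref{standard}) is bijective if and only if $f(X)$ is a unit of $C$. So this is the condition for the $kQ$-action on $X$ to extend to an action of $\Lambda$. The extension is unique and $C$-linear, since $kQ\to\Lambda$ is an epimorphism. Hence $[R_f/G]$ is the stack of $\Lambda$-modules of dimension vector $d'$, and Morita equivalence identifies it with $[R_{d'}/G_{d'}]$.

The Picard group of $[R_f/G]$ is the character group of $G$ modulo $\chi$, so it has rank $|I|-1$. The rank of the Picard group of $[R_{d'}/G_{d'}]$ is the number of vertices in the support of $d'$. Thus $d'$ is sincere.

Let $\epsilon_i\in kQ$ be the idempotent at $i$. For a $\Lambda$-module $X$, we have $X_i=\Hom_\Lambda(\Lambda\epsilon_i,X)$. Decomposing $\Lambda\epsilon_i$ into indecomposable projectives gives the second property, since each of these occurs in $\Lambda=\bigoplus_i\Lambda\epsilon_i$.

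Let $X\in R_f$. A subrepresentation $X'$ satisfies $\Hom(E,X')=0$, so it belongs to $E^\perp$ if and only if $\chi(X')=0$. By Lemma \ref{shift}, $X$ is therefore $\theta$-semistable if and only if $\theta(X')\leq0$ for all subrepresentations $X'$ in $E^\perp$. This is $\theta'$-semistability. If $X$ is semistable and $\theta(X')=0$, then $X'\oplus X/X'$ is semistable. So it lies in $R_f$, and $X'$ belongs to $E^\perp$. Thus the stable loci correspond as well.

Finally, the isomorphism of stacks matches the remaining $r-1$ unstable divisors with those of $(Q',d',\theta')$, since the groups are connected. \hb

The next corollary extends the results of \cite{BBFR} to all fine moduli spaces for quivers without oriented cycles.

\begin{corollary}\label{endo} Let $M$ be fine, and let $Q'$ and $r$ be as in Theorem \ref{reduce}.
\begin{enumerate}
\item The Picard group of $M$ is free of rank $|I|-r-1$.
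\item The indecomposable summands of $U$ form, up to repetition, a strong exceptional collection $(U'_j)_{j\in I'}$ with endomorphism algebra $kQ'$. So $\End(U)$ is hereditary, and the bounded derived category of finite dimensional right $kQ'$-modules embeds fully faithfully into $D^b({\rm coh}\,M)$.
\item The natural map $kQ\to\End(U)$ is an isomorphism if and only if $r=0$.
\item The space $H^0(M,T_M)$ is isomorphic to the Hochschild cohomology $HH^1(kQ')$.
\end{enumerate}
\end{corollary}

\proof By Theorem \ref{reduce}, $M$ is a fine moduli space for $(Q',d',\theta')$. For a suitable universal representation $(U'_j)$ of $Q'$, the bundle $U$ is a direct sum of copies of the $U'_j$, all of which occur. Since $Q'$ has no unstable divisors, $\Pic(M)$ is the character group of $G_{d'}/\Gm$. This proves the first part.

By Theorem \ref{main}, $\Hom(U'_i,U'_j)$ is the space of equivariant polynomial maps $R_{d'}\to\Hom_k(V'_i,V'_j)$. We view these as invariants of the quiver obtained by adding an arrow $j\to i$ to $Q'$, which are linear in the new arrow. By \cite{Do}, the invariants of a quiver are generated by the coefficients of the characteristic polynomials along oriented cycles. Here every such cycle passes through the new arrow. So our space is spanned by the paths from $i$ to $j$ in $Q'$. These give non-zero maps because $d'$ is sincere, and they have pairwise different multidegrees in the arrows. Thus they form a basis.

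Together with Corollary \ref{schofield}, this proves the second part. It also proves the third, since $\End(U)$ has exactly $|I|-r$ simple modules. Finally, taking global sections in (\ref{tangent}) for $Q'$ shows that $H^0(M,T_M)$ is the cokernel of the commutator map
$$\bigoplus_{i\in I'}k\epsilon_i\to\bigoplus_{\alpha:i\to j}\epsilon_j\,kQ'\epsilon_i.$$
This cokernel is $HH^1(kQ')$ by \cite{Ha}. \hb

\section{Relation to Brauer groups}

In this section, $k$ has characteristic zero and $R^\st\neq\emptyset$, but the moduli space $M^\st$ of stable representations need not be fine. Write $d=g\delta$ with $\delta$ indivisible. Reineke and Schr\"oer (\cite{RS}) proved that $\Br(M^\st)$ is cyclic of order $g$ if $R\setminus R^\st$ has codimension at least two. They also treated the multiple loop and Kronecker quivers, and conjectured that the result holds in general.

We call $\theta$ {\it generic} if $\theta(e)\neq0$ for all $0<e<d$ which are not multiples of $\delta$.

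\begin{theorem}\label{brauer} If $Q$ has no oriented cycles and $\theta$ is generic, then $\Br(M^\st)$ is cyclic of order $g$. It is generated by the class of the $\Gm$-gerbe $[R^\st/G]\to M^\st$.
\end{theorem}

\proof The third property in Theorem \ref{reduce} shows that the reduction preserves both $g$ and genericity. So we can assume that there are no unstable divisors. In this proof, $H_G$ denotes equivariant \'etale cohomology.

We claim that, for all $n\geq 1$, the group $H^2_G(R^\st,\mu_n)$ is generated by the Chern classes of characters of $G$. This is true for $R$ in place of $R^\st$. By purity, it remains true after removing a closed $G$-stable subset of codimension at least two.

By genericity, a semistable point which is not stable lies in a product $R_{b\delta}*R_{a\delta}$ with $a,b\geq1$ and $a+b=g$. In particular, $g\geq2$ if such a point exists. Since $d=g\delta$ is a Schur root, (\cite{Sc2}, Theorem 3.8) then gives $\langle\delta,\delta\rangle<0$. By Lemma \ref{codim}, the product has codimension at least $-ab\langle\delta,\delta\rangle$. The claim follows, unless $R^\sst\neq R^\st$, $g=2$ and $\langle\delta,\delta\rangle=-1$.

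In this remaining case, semistable representations of dimension vector $\delta$ exist and are stable. Their moduli space $M_\delta$ is a smooth projective surface, which is rational by \cite{Sc3}. So $M_\delta\times M_\delta$ is simply connected, and so is the complement $B$ of its diagonal, which has codimension two.

Let $Y^\circ\subset Y_\delta$ be the set of pairs $(X,X')$ such that $X'$ and $X/X'$ are stable and not isomorphic, and the extension does not split. Between two non-isomorphic stable representations of dimension vector $\delta$, the space $\Hom$ is zero, and so $\Ext^1$ is one-dimensional. Hence $Y^\circ$ is open and non-empty, and $[Y^\circ/G]$ is a $\Gm$-gerbe over $B$. In particular,
$$H^1_G(Y^\circ,{\bf Z}/n)=0.$$
Put $R'=R^\sst\setminus m(Y_\delta\setminus Y^\circ)$. Since $\dim Y_\delta=\dim R-1$, this open set has a complement of codimension at least two in $R$. It contains $R^\st$, and $R'\setminus R^\st=R'\cap{\cal E}_\delta$.

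For $(X,X')\in Y^\circ$, the subrepresentation $X'$ is the socle of $X$ in the category of semistable representations of slope $0$. It is therefore the only subrepresentation of dimension vector $\delta$. As in Lemma \ref{strata}, $m$ identifies $Y^\circ$ with the smooth divisor $R'\setminus R^\st$ in $R'$. The Gysin sequence
$$H^2_G(R',\mu_n)\to H^2_G(R^\st,\mu_n)\to H^1_G(Y^\circ,{\bf Z}/n)=0$$
now proves the claim.

By the claim and the Kummer sequence, $H^2_G(R^\st,\Gm)$ has no torsion. The Leray spectral sequence of the gerbe gives the standard exact sequence
$$\Pic^G(R^\st)\to{\bf Z}\to\Br(M^\st)\to H^2_G(R^\st,\Gm).$$
Here the first map is the weight of the scalars, and the second maps $1$ to the class of the gerbe, up to sign. The last map is zero because $\Br(M^\st)$ is a torsion group. The group $\Pic^G(R^\st)$ is generated by the characters $k_\sigma$, and their weights $\sigma(d)$ form the subgroup $g{\bf Z}$. \hb

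Genericity cannot be omitted from the theorem.

\example Consider the quiver with two sources, two sinks, and one arrow from each source to each sink. Give the sources the weight $1$ and the sinks the weight $-1$. Let $Q$ be obtained by glueing two copies along a source, let $\theta$ be the sum of the two stabilities, and let all $d_i$ equal $1$.

Suppose all eight arrows act by non-zero scalars. A subrepresentation has weight $\leq0$ in each copy, with equality only if it is zero or everything there. Since the copies share a vertex, the representation is stable.

Suppose instead that some arrow acts by zero. Its source and the other sink of the same copy support a subrepresentation of weight $0$, where we add the whole second copy if this source is the common vertex. So the representation is not stable.

Thus $M^\st\simeq\Gm^8/\Gm^6\simeq\Gm^2$. The Brauer group of this torus is ${\bf Q}/{\bf Z}$, although $g=1$.

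Several natural problems remain open after these results.

\questions
\begin{enumerate}
\item Can the exceptional collection of Corollary \ref{endo} always be extended to a full one? For which stabilities is $U$ a direct summand of a tilting bundle?
\item Theorem \ref{main} allows oriented cycles, but Theorem \ref{reduce} does not. What is $\End(U)$ in the presence of cycles?
\item Theorem \ref{main} also applies when $R^\sst\neq R^\st$. Which of the resulting singular moduli spaces are rigid?
\end{enumerate}

\end{document}
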